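\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{The Polynomial-Time Permuted Codes Conjecture is False}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The use of low-degree lower bounds as evidence of hardness rests on the belief that noise and symmetry together disable algebraic algorithms. The known counterexamples to Hopkins' low-degree conjecture either need quasi-polynomial time or fool polynomials of only polylogarithmic degree. They leave standing the cryptographic form of this belief, the \emph{permuted codes conjecture} of Christ, Golowich, Gunn, Moitra and Wichs. It asserts that independent noisy codewords of any linear code of polynomial dual distance look uniform once the coordinates, and the alphabet at each coordinate, are secretly permuted.

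We disprove this conjecture. For every noise rate $\eta<1$ we give explicit codes of length $n$ over a constant alphabet, with dual distance $\Omega(n)$, for which $O(\log n)$ permuted noisy codewords can be distinguished from uniform in deterministic polynomial time. The same testing problem has zero low-degree advantage at degree $\Omega(n)$ and requires $2^{\Omega(n)}$ statistical queries. At a small constant noise rate the code can be binary, or it can have dual distance $(1-\varepsilon)n$. The algorithm does not need to know the code. At small constant noise it applies to all one-point algebraic geometry codes of constant alphabet and linear designed distance.

As a consequence, Hopkins' conjecture fails in polynomial time for a random graph all of whose induced subgraphs on $\Omega(n)$ vertices are exactly uniform, even if a constant fraction of the edges is corrupted adversarially.
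\end{abstract}

\section{Introduction}

Many questions in statistics and cryptography ask for an efficient test between a \emph{null} distribution and a \emph{planted} one. A standard way to argue that no such test exists is to bound the \emph{low-degree advantage}. At degree $D$, this is the largest shift in the mean of a degree-$D$ polynomial between the two distributions, measured in null standard deviations \cite{Hop18,KWB19}. If the null is uniform and every $D$ coordinates of the planted distribution are uniform, the advantage is zero.

Algebraic algorithms are the known exception to this heuristic, and two safeguards are used against them. Noise defeats Gaussian elimination. It does not defeat decoders for error-correcting codes \cite{HW21}, but decoders need to know which coordinate is which, so one also asks for symmetry. For graphs, Hopkins' \emph{low-degree conjecture} \cite{Hop18} says the following. If a planted distribution is invariant under relabeling the vertices and has bounded advantage against $G(n,1/2)$ at degree $(\log n)^{1+\Omega(1)}$, then after any constant amount of noise no polynomial-time test has error $o(1)$. A stronger form predicts that degree $D$ rules out time $n^{D/\mathrm{polylog}(n)}$.

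\paragraph{Known counterexamples}
Buhai, Hsieh, Jain and Kothari \cite{BHJK25} refuted the stronger form. Their distribution fools degree $n^{1-O(\varepsilon)}$ at noise rate $\varepsilon$, and their test takes quasi-polynomial time because it guesses part of the hidden permutation. Mao \cite{Mao26} refuted the polynomial-time form with a rank test that never looks for the permutation. That distribution comes from a punctured Reed--Muller code, and it fools only polylogarithmic degree. Both results are for small noise rates. One could therefore still hope that failure of \emph{polynomial} degree rules out \emph{polynomial} time, at least when the input consists of independent samples with a very large symmetry group.

\paragraph{The permuted codes conjecture}
Christ, Golowich, Gunn, Moitra and Wichs \cite{CGGMW25} formulated such a statement. They used it to construct pseudorandom codes \cite{CG24}, and from them watermarks for generative models.

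\begin{definition}[Permuted noisy codewords]\label{def:permuted}
Let $C\subseteq\Sigma^n$ be a code, $\eta\in[0,1)$ and $T\ge1$. A \emph{key} consists of a permutation $\pi$ of $[n]$ and permutations $\tau_1,\dots,\tau_n$ of $\Sigma$. The distribution $\cP_{C,\eta,T}$ on $\Sigma^{T\times n}$ is generated as follows.
\begin{enumerate}[(1)]
\item Draw a uniformly random key and independent uniform codewords $c^1,\dots,c^T\in C$.
\item Set $Y_{t,x}=\tau_x(c^t_{\pi(x)})$ for $t\in[T]$ and $x\in[n]$.
\item Replace each entry of $Y$, independently with probability $\eta$, by a uniform symbol.
\end{enumerate}
We write $\cQ_T$ for the uniform distribution on $\Sigma^{T\times n}$.
\end{definition}

A linear code has \emph{dual distance} at least $d$ exactly when every $d-1$ coordinates of a random codeword are uniform. In that case $\cP_{C,\eta,T}$ has zero advantage against $\cQ_T$ at degree $d-1$, for every $T$.

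\begin{conjecture}[Permuted codes conjecture \cite{CGGMW25}]\label{conj:pc}
Let $C_n$ be linear codes of length $n$, alphabet size at most $\mathrm{poly}(n)$ and dual distance $n^{\Omega(1)}$. For every constant $\eta>0$ and every $T\le \mathrm{poly}(n)$, no polynomial-time algorithm distinguishes $\cP_{C_n,\eta,T}$ from $\cQ_T$ with non-negligible advantage.
\end{conjecture}

\paragraph{Evidence for the conjecture}
Christ et al.\ prove Conjecture~\ref{conj:pc} for a class of distinguishers that includes read-once branching programs. They also derive it from a general form of the permuted puzzles conjecture, which arose in private information retrieval \cite{BHW19,BW21}. Neither counterexample above applies to it. The test of \cite{BHJK25} is too slow and its rows are not independent codewords, while the code of \cite{Mao26} has too small a dual distance.

\subsection{Our Results}

We show that Conjecture~\ref{conj:pc} fails even for constant alphabets, linear dual distance and logarithmically many samples, and that no constant noise rate repairs it.

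\begin{theorem}[Conjecture~\ref{conj:pc} is false]\label{thm:main}
In each of the following cases there are explicit linear codes $C_n$, a number $T=O(\log n)$, and a deterministic polynomial-time algorithm that distinguishes $\cP_{C_n,\eta,T}$ from $\cQ_T$ with error $n^{-\Omega(1)}$.
\begin{enumerate}[(a)]
\item \textbf{Every noise rate.} The constant $\eta<1$ is arbitrary. The codes exist for all large $n$, over a fixed field depending on $\eta$, and have dual distance $\Omega(n)$.
\item \textbf{Binary codes.} The rate $\eta$ is at most an absolute constant $\eta_0>0$. The codes exist for all large $n$, are binary, and have dual distance greater than $n/96$.
\item \textbf{Nearly full dual distance.} The constant $\varepsilon>0$ is arbitrary and $\eta\le\eta_0(\varepsilon)$, where $\eta_0(\varepsilon)>0$. The codes exist for infinitely many $n$, over a fixed field depending on $\varepsilon$, and have dual distance at least $(1-\varepsilon)n$.
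\end{enumerate}
\end{theorem}

For constant $\eta>0$ these problems also require $2^{\Omega(n)}$ statistical queries of tolerance $2^{-\Omega(n)}$ (Lemma~\ref{lem:sq}). So the low-degree and statistical query heuristics both predict essentially exponential hardness for a noisy, symmetric problem with independent samples, and the problem is solvable in polynomial time.

The codes are standard algebraic geometry codes, with no gadget added to help the distinguisher. Theorem~\ref{thm:geometric} gives a single algorithm, independent of the curve, for all codes of this kind with given parameters. It also covers binary BCH codes of linear designed distance.

Our second result returns to Hopkins' setting. It combines the polynomial running time of \cite{Mao26} with a degree larger than that of \cite{BHJK25}, and it allows worst-case noise.

\begin{theorem}[Informal; see Theorem~\ref{thm:graph}]\label{thm:graph-informal}
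There is an efficiently samplable, permutation-invariant distribution on $n$-vertex graphs under which any $n/96$ vertices induce a uniformly random graph. A polynomial-time algorithm distinguishes it from $G(n,1/2)$ even after an adversary changes a small constant fraction of all vertex pairs.
\end{theorem}

\paragraph{Interpolating without labels}
A codeword of an algebraic geometry code lists the values of a function $f$ at points $P_1,\dots,P_n$ of a curve, where $f$ has at most $Rn$ poles and $R<1$. Given $T$ codewords, the $i$-th column is the point $(f_1(P_i),\dots,f_T(P_i))\in\F_q^T$. Permuting the columns does not change this set of points.

Suppose a polynomial $Q$ of degree $\Delta$ vanishes to order $M$ at almost all of these points. Then $Q(f_1,\dots,f_T)$ has about $Mn$ zeros and at most $\Delta Rn$ poles. If $M/\Delta>R$, it is identically zero, and so $Q$ also vanishes at a column that we \emph{held out}. For uniform columns this is very unlikely.

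Only the ratio $M/\Delta$ matters here, so we can take $M$ and $\Delta$ proportional to $T$. The space of polynomials then has dimension $2^{O(T)}$, and each point uses up only a $2^{-\Omega(T)}$ fraction of it. With $T=\Theta(\log n)$ the dimension is polynomial, and there is room for many more than $n$ points. We spend this room on the noise and on the alphabet permutations. For every column, every relabeling of its symbols, and every guess of its uncorrupted entries, we make $Q$ vanish to order $M$ along the whole affine subspace consistent with the guess. One of these subspaces contains the true point, and we never need to know which.

\paragraph{Earlier ideas that we use}
Interpolation with multiplicities is the basis of the Guruswami--Sudan decoder \cite{GS99}, and interpolation in many variables for interleaved codewords goes back to Coppersmith and Sudan \cite{CS03}. These decoders know the evaluation points. To our knowledge, the idea of interpolating with high multiplicity through all columns but one, and then testing the remaining column, is due to Ghoshal, Ishai, Jain and Sun \cite{GIJS26}, who distinguish McEliece public keys in quasi-polynomial time. From Mao \cite{Mao26} we take the use of a polynomial lift of $O(\log n)$ rows, the observation that some columns then escape the noise entirely, and the embedding of a code into a graph. Lemma~\ref{lem:closure} is a version with multiplicities of a theorem of Nie and Wang \cite{NW15}.

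The main new step is the interpolation along subspaces. Only an $n^{-\Omega(1)}$ fraction of the columns escapes the noise, and at linear dual distance so few columns are exactly uniform. A test must therefore use columns that contain errors. Interpolating along subspaces lets ours use almost all of them.

\subsection{Discussion}

\paragraph{What is and is not broken?}
Theorem~\ref{thm:main} refutes Conjecture~\ref{conj:pc} and any general statement that implies it. Theorem~\ref{thm:geometric} shows that permuted algebraic geometry codes over small alphabets are not pseudorandom in the parameter ranges it covers. Our algorithm tries all permutations of the alphabet, so it does not apply to Reed--Solomon or Reed--Muller codes over alphabets of polynomial size. Those instances of the assumption are unaffected. We distinguish but do not recover the key, and the exponent of our running time is a large constant.

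\paragraph{Reformulating the conjectures?}
Several natural restrictions are now seen to be insufficient, even together: linear degree, independent samples, invariance under all permutations of coordinates and symbols, and a constant noise rate close to one. Our examples use a secret shared by all coordinates and a correlation $1-\eta$ bounded away from zero. They say nothing about models with independent latent vertex labels, or about correlation $n^{-\Omega(1)}$. We also leave open whether binary linear codes violate Conjecture~\ref{conj:pc} at every noise rate.

\section{Permuted Codes vs Interpolation with Multiplicities}\label{sec:codes}

This section proves Theorem~\ref{thm:main}. Logarithms are in base two, and $n$ is large in terms of all fixed parameters. Curves are smooth, projective and geometrically irreducible. For a divisor $G$ on a curve, $L(G)$ denotes its Riemann--Roch space.

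Let $\Sigma$ be an alphabet with $|\Sigma|!\le n$. Let $k\ge1$ be a constant such that $q=|\Sigma|^k$ is a prime power, and fix a bijection $\iota:\Sigma^k\to\F_q$.

\begin{definition}[Geometric code]\label{def:geometric}
A code $C\subseteq\Sigma^n$ is \emph{$(k,R)$-geometric} if there are
\begin{itemize}
\item a curve over a finite field containing $\F_q$, with distinct rational points $P_1,\dots,P_N$, where $N\ge n^{2/3}$;
\item an effective divisor $G$ whose support avoids these points, with $\deg G\le RN$;
\item disjoint $k$-tuples $I_1,\dots,I_N$ of coordinates, called \emph{blocks},
\end{itemize}
such that for every $c\in C$ there is $f\in L(G)$ with $\iota(c|_{I_i})=f(P_i)$ for all $i\in[N]$.
\end{definition}

Coordinates outside the blocks are unconstrained.

\begin{theorem}\label{thm:geometric}
Fix $k\ge1$. The statement below holds in each of the following two cases.
\begin{enumerate}[(i)]
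\item $R\in(0,1)$ is arbitrary, and $\eta_0>0$ is small enough in terms of $k$ and $R$.
\item $\eta_0\in(0,1)$ is arbitrary, $R>0$ is a suitable constant depending on $k$ and $\eta_0$, and $q\ge 1/R$.
\end{enumerate}
There are $T=O(\log n)$ and a deterministic $n^{O(1)}$-time algorithm $\cA$ such that
\begin{itemize}
\item \textbf{Null case:} $\Pr_{Y\sim\cQ_T}[\cA(Y)=1]\le n^{-3}$.
\item \textbf{Planted case:} $\Pr_{Y\sim\cP_{C,\eta,T}}[\cA(Y)=1]\ge1-n^{-\Omega(1)}$ for every $(k,R)$-geometric code $C\subseteq\Sigma^n$ and every $\eta\le\eta_0$.
\end{itemize}
\end{theorem}

\begin{remark}[Scope]
The planted guarantee holds for every fixed key and every fixed choice of codewords, since the proof uses only the randomness of the noise. Taking the curve to be the projective line over $\F_{2^m}$ shows that extended primitive binary BCH codes of designed distance $\delta 2^m$ are $(1,1-\delta)$-geometric.
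\end{remark}

\subsection{Preliminaries on Curves and Multiplicities}

\begin{fact}[See \cite{Sti09}]\label{fact:curves}
Let $G$ be an effective divisor on a curve of genus $g$.
\begin{enumerate}[(1)]
\item A polynomial of degree at most $u$ in elements of $L(G)$ lies in $L(uG)$. A nonzero element of $L(uG)$ has at most $u\deg G$ zeros, counted with multiplicity.
\item Every divisor $E$ with $\deg E\ge2g-1$ satisfies $\dim L(E)=\deg E+1-g$.
\end{enumerate}
\end{fact}

\begin{fact}[Garcia--Stichtenoth tower \cite{GS96,SAKSD01}]\label{fact:tower}
Fix a prime power $\ell$. For every $i\ge1$ there is a curve over $\F_{\ell^2}$ of genus at most $\ell^i$ with distinct rational points $P_\infty,P_1,\dots,P_N$, where $N=(\ell-1)\ell^i$. For $m\le N$, a generator matrix of the code $\{(f(P_1),\dots,f(P_N)):f\in L(mP_\infty)\}$ can be computed in time $\mathrm{poly}(N)$.
\end{fact}

For $e\in\mathbb{Z}_{\ge0}^T$ and $A\subseteq[T]$, write $|e|=\sum_te_t$ and $|e|_A=\sum_{t\in A}e_t$. The \emph{Hasse derivatives} $Q^{(e)}$ of a polynomial $Q$ in $T$ variables are defined by
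\[
Q(z+Z)=\sum_eQ^{(e)}(z)\,Z^e .
\]
The \emph{multiplicity} $\mult(Q,z)$ is the least $|e|$ with $Q^{(e)}(z)\ne0$, and it is infinite if $Q=0$.

\begin{fact}[See \cite{DKSS13}]\label{fact:mult}
Let $Q\in\F_q[Z_1,\dots,Z_T]$ have degree at most $\Delta$.
\begin{enumerate}[(1)]
\item $Q^{(e)}$ has degree at most $\Delta-|e|$, and $\mult(Q^{(e)},z)\ge\mult(Q,z)-|e|$.
\item If $Q\ne0$, then $\sum_{z\in\F_q^T}\mult(Q,z)\le\Delta\, q^{T-1}$.
\end{enumerate}
\end{fact}

\subsection{The Distinguishing Algorithm}\label{sec:algorithm}

The algorithm has integer parameters $1\le a\le T$ and $1\le s\le M\le\Delta$. Let $V$ be the space of polynomials over $\F_q$ in $T$ variables of total degree at most $\Delta$.

\begin{definition}[Reading]
A \emph{reading} $r$ consists of distinct columns $x_1,\dots,x_k\in[n]$ and permutations $\rho_1,\dots,\rho_k$ of $\Sigma$. Its \emph{value} on $Y\in\Sigma^{T\times n}$ is the point $y^r\in\F_q^T$ with
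\[
y^r_t=\iota\big(\rho_1(Y_{t,x_1}),\dots,\rho_k(Y_{t,x_k})\big).
\]
Two readings are \emph{disjoint} if they have no column in common.
\end{definition}

There are at most $(n\,|\Sigma|!)^k\le n^{2k}$ readings. On input $Y$, the algorithm $\cA$ does the following.
\begin{enumerate}
\item For each reading $r$, compute the subspace $W_r$ of all $Q\in V$ that satisfy
\begin{equation}\label{eq:constraint}
Q^{(e)}(y^{r'})=0\qquad\text{whenever }|e|_A<M,
\end{equation}
for every reading $r'$ disjoint from $r$ and every $A\subseteq[T]$ of size $a$.
\item Output $1$ if there is a reading $r$ such that $\mult(Q,y^r)\ge s$ for every $Q\in W_r$. Otherwise output $0$.
\end{enumerate}

Condition \eqref{eq:constraint} says that $Q$ vanishes to order $M$ along the affine subspace of points that agree with $y^{r'}$ on $A$. Both steps are linear algebra over $\F_q$, with $\dim V\le2^{T+\Delta}$ unknowns and at most $n^{2k}2^T\dim V$ equations for each $r$. So $\cA$ runs in polynomial time whenever $T,\Delta=O(\log n)$.

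\paragraph{Null case}
We first show that a subspace of small codimension has few common zeros of high multiplicity.

\begin{lemma}\label{lem:closure}
Assume $sq>\Delta$. For a subspace $W\subseteq V$, let
\[
S(W)=\{z\in\F_q^T:\mult(Q,z)\ge s\text{ for all }Q\in W\}.
\]
Then $|S(W)|/q^T\le\codim W/\dim V$.
\end{lemma}

\begin{proof}
Consider the linear functionals $Q\mapsto Q^{(e)}(z)$ on $V$, for $|e|<s$ and $z\in\F_q^T$. A polynomial killed by all of them has total multiplicity at least $sq^T>\Delta q^{T-1}$, so it is zero by Fact~\ref{fact:mult}. Hence these functionals span $V^*$. Choose a basis among them, indexed by pairs $(e_i,z_i)$ for $1\le i\le\dim V$.

For each $u\in\F_q^T$, the map $Q\mapsto Q(\cdot+u)$ is an automorphism of $V$. So the pairs $(e_i,z_i+u)$ also index a basis of $V^*$. The basis elements with $z_i+u\in S(W)$ vanish on $W$, so there are at most $\codim W$ of them. For a uniformly random $u$, their expected number is $\dim V\cdot|S(W)|/q^T$.
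\end{proof}

Let $\theta$ be the fraction of the exponents $e$ with $|e|\le\Delta$ that satisfy $|e|_A<M$. It is the same for all sets $A$ of size $a$. Choosing the entries of $e$ inside and outside $A$ separately gives, with $b=T-a$,
\begin{equation}\label{eq:theta}
\theta\le\binom{a+M-1}{a}\binom{b+\Delta}{b}\Big/\binom{T+\Delta}{T}.
\end{equation}

\begin{lemma}\label{lem:null}
If $sq>\Delta$, then $\Pr_{Y\sim\cQ_T}[\cA(Y)=1]\le n^{4k}\binom Ta\theta$.
\end{lemma}

\begin{proof}
Fix a reading $r$. Each pair $(r',A)$ contributes $\theta\dim V$ equations to \eqref{eq:constraint}, so $\codim W_r\le n^{2k}\binom Ta\theta\dim V$. The space $W_r$ depends only on the columns that $r$ does not use. Thus $y^r$ is uniform in $\F_q^T$ and independent of $W_r$. By Lemma~\ref{lem:closure}, it lies in $S(W_r)$ with probability at most $n^{2k}\binom Ta\theta$. A union bound over $r$ finishes the proof.
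\end{proof}

\paragraph{Planted case}
The next lemma is deterministic. It needs one block with no errors and many blocks with enough correct entries.

\begin{lemma}\label{lem:planted}
Let $P_1,\dots,P_N$ and $G$ be as in Definition~\ref{def:geometric}, and let $f_1,\dots,f_T\in L(G)$ take values in $\F_q$ at these points. Let $r_1,\dots,r_N$ be pairwise disjoint readings, and put
\[
A_i=\{t\in[T]:y^{r_i}_t=f_t(P_i)\}.
\]
Suppose that $A_h=[T]$ for some $h$, and that $|A_i|\ge a$ for at least $N'$ indices $i\ne h$, where
\begin{equation}\label{eq:zeros}
N'\cdot\frac{M-s+1}{\Delta-s+1}>\deg G .
\end{equation}
Then $\cA(Y)=1$.
\end{lemma}

\begin{proof}
Write $z_i=(f_1(P_i),\dots,f_T(P_i))$, so that $y^{r_h}=z_h$. Fix $Q\in W_{r_h}$. We show that $\mult(Q,z_h)\ge s$.

Let $i\ne h$ have $|A_i|\ge a$, and choose $A\subseteq A_i$ of size $a$. By \eqref{eq:constraint}, every monomial $Z^e$ of $Q(y^{r_i}+Z)$ has $|e|_A\ge M$. The vector $z_i-y^{r_i}$ is zero on $A$, so substituting $Z+z_i-y^{r_i}$ for $Z$ preserves this property. Hence $\mult(Q,z_i)\ge M$.

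Now fix $e$ with $u=|e|\le s-1$, and consider the function
\[
F=Q^{(e)}(f_1,\dots,f_T)
\]
on the curve. By Facts~\ref{fact:curves} and~\ref{fact:mult}, $F\in L((\Delta-u)G)$. For each $i$ as above, $Q^{(e)}$ has multiplicity at least $M-u$ at $z_i$. So $F$ is a linear combination of products of at least $M-u$ factors of the form $f_t-f_t(P_i)$, and it vanishes to order at least $M-u$ at $P_i$.

Since $M\le\Delta$, the ratio $(M-u)/(\Delta-u)$ is nonincreasing in $u$. So \eqref{eq:zeros} gives $N'(M-u)>(\Delta-u)\deg G$, and Fact~\ref{fact:curves} forces $F=0$. In particular $Q^{(e)}(z_h)=F(P_h)=0$. This holds for all $|e|<s$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:geometric}}\label{sec:parameters}

Fix the key and the codewords $c^1,\dots,c^T$, and let $f_t\in L(G)$ be the function belonging to $c^t$. Let $r_i$ be the reading that takes the columns $x\in\pi^{-1}(I_i)$, in the order given by $I_i$, with the permutations $\tau_x^{-1}$. These readings are pairwise disjoint.

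Call row $t$ \emph{clean} at block $i$ if the noise did not touch its $k$ entries in these columns. In that case $t\in A_i$. These events are independent over all pairs $(t,i)$, and each has probability at least $(1-\eta_0)^k$. Call a block \emph{perfect} if all $T$ rows are clean at it, and \emph{bad} if fewer than $a$ rows are. In both cases of the theorem we set
\[
s=\lfloor T/2\rfloor+1 .
\]

\paragraph{Case (i): every $R<1$}
Let $\gamma=(1-R)/4$ and $c=2(4k+3)/\gamma$. Choose $\beta\in(0,1/2)$ with $3H(\beta)\le\gamma/2$, where $H$ is the binary entropy. Set
\[
T=\lceil c\log n\rceil,\qquad \Delta=T,\qquad M=\lceil(1-\gamma)T\rceil,\qquad b=\lfloor\beta T\rfloor,\qquad a=T-b .
\]
Then $s\le M\le\Delta$ and $sq\ge2s>\Delta$.

We first bound the null error. For $1\le j\le T$ we have $\binom{T+j}{T}\ge2\binom{T+j-1}{T}$. Since $T-M+1>\gamma T$, it follows that
\[
\binom{a+M-1}{a}\le\binom{T+M-1}{T}\le2^{-\gamma T}\binom{2T}{T}.
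\]
By \eqref{eq:theta},
\[
\binom Ta\theta\le2^{-\gamma T}\binom Tb\binom{2T}{b}\le2^{-\gamma T+3H(\beta)T}\le2^{-\gamma T/2}\le n^{-4k-3}.
\]
Lemma~\ref{lem:null} now gives null error at most $n^{-3}$.

Next we check \eqref{eq:zeros}. Since $\Delta-s+1\ge T/2$ and $\Delta-M\le\gamma T$, the ratio in \eqref{eq:zeros} is at least $1-2\gamma$. Also $(1-\gamma)(1-2\gamma)>1-4\gamma=R$. Therefore
\begin{equation}\label{eq:enough}
N'\ge(1-\gamma)N\quad\text{implies \eqref{eq:zeros}.}
\end{equation}

Choose a constant $p\in[1/2,1)$ with $p^c\ge2^{-1/3}$ and $(1-p)^\beta\le1/4$. Suppose the rows are clean at a given block independently, each with probability at least $p$. A bad block has more than $\beta T$ rows that are not clean. Hence
\begin{equation}\label{eq:block}
\Pr[\text{perfect}]\ge p^T\ge\tfrac12n^{-1/3},
\qquad
\Pr[\text{bad}]\le2^T(1-p)^{\beta T}\le2^{-T}\le\tfrac1n .
\end{equation}
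Take $\eta_0>0$ with $(1-\eta_0)^k\ge p$. Since $N\ge n^{2/3}$, some block is perfect except with probability $\exp(-n^{1/3}/2)$. By Markov's inequality, at most $\gamma N/4$ blocks are bad except with probability $4/(\gamma n)$. On these two events, Lemma~\ref{lem:planted} applies by \eqref{eq:enough}, and $\cA$ outputs $1$.

\paragraph{Case (ii): every $\eta_0<1$}
Let $p=\min\{1/2,(1-\eta_0)^k\}$. Choose an integer $B$ with $B^{p/2}\ge8p^{-4(4k+3)}$, and let $R=1/(5B)$. Set
\[
T=\Big\lfloor\frac{\log n}{2\log(1/p)}\Big\rfloor,\qquad \Delta=BT,\qquad M=T,\qquad a=\lceil pT/2\rceil,\qquad b=T-a .
\]
Then $s\le M\le\Delta$, and $sq>\Delta$ because $q\ge1/R=5B$. The choice of $T$ gives $p^T\ge n^{-1/2}$ and $p^{4T}\le p^{2(T+1)}\le1/n$.

For the null error, note that $\binom{a+M-1}{a}\le4^T$ and
\[
\binom{T+\Delta}{T}=\binom{b+\Delta}{b}\prod_{j=b+1}^{T}\frac{\Delta+j}{j}\ge\binom{b+\Delta}{b}B^a .
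\]
By \eqref{eq:theta},
\[
\binom Ta\theta\le8^TB^{-pT/2}\le p^{4(4k+3)T}\le n^{-4k-3},
\]
and Lemma~\ref{lem:null} again gives null error at most $n^{-3}$.

In the planted case each block is perfect with probability at least $n^{-1/2}$, so some block is perfect except with probability $\exp(-n^{1/6})$. By the Chernoff bound, a block is bad with probability at most $\exp(-pT/8)=n^{-\Omega(1)}$. By Markov's inequality, at most $N/4$ blocks are bad except with probability $n^{-\Omega(1)}$. On these events we may take $N'\ge N/2$, and
\[
N'\cdot\frac{M-s+1}{\Delta-s+1}\ge\frac N2\cdot\frac{T/2}{BT}=\frac N{4B}>RN\ge\deg G .
\]
So $\cA$ outputs $1$ by Lemma~\ref{lem:planted}. In both cases $T,\Delta=O(\log n)$, so the running time is polynomial. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:examples}

It remains to supply geometric codes of large dual distance. The following bound is standard.

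\begin{lemma}\label{lem:codes}
Let $\ell$ be a prime power, $R\in(0,1)$ and $N=(\ell-1)\ell^i$. There is an explicit linear $(1,R)$-geometric code in $\F_{\ell^2}^N$, with $N$ blocks, in which any $t\le\big(R-\frac2{\ell-1}\big)N$ coordinates of a random codeword are uniform.
\end{lemma}

\begin{proof}
Use the code of Fact~\ref{fact:tower} with $G=\lfloor RN\rfloor P_\infty$. The genus satisfies $g\le N/(\ell-1)$, so $t+2g\le\deg G$. Let $E$ be the sum of any $t$ of the points $P_i$. By Fact~\ref{fact:curves}, $\dim L(G)-\dim L(G-E)=t$. Evaluation at these $t$ points has kernel $L(G-E)$, so it maps $L(G)$ onto $\F_{\ell^2}^t$.
\end{proof}

Appending independent uniform coordinates to a linear code preserves linearity and the uniformity of any $t$ coordinates. The code remains geometric as long as $N\ge n^{2/3}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Apply Theorem~\ref{thm:geometric}(ii) with $k=1$ and any $\eta_0\in(\eta,1)$ to obtain $R$. Let $\ell$ be a power of two with $\ell-1\ge4/R$, so that $q=\ell^2\ge1/R$. Take the largest $N=(\ell-1)\ell^i$ with $N\le n$, and extend the code of Lemma~\ref{lem:codes} to length $n$. Then $N>n/\ell$, and the dual distance exceeds $RN/2=\Omega(n)$.

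(b) Let $\ell=4$, $R=5/6$, $\Sigma=\F_2$ and $k=4$, and let $\iota:\F_2^4\to\F_{16}$ be $\F_2$-linear. Take the largest $N=3\cdot4^i$ with $4N\le n$, so that $N>n/16$. Write each symbol of the code of Lemma~\ref{lem:codes} as four bits, and extend to length $n$. The result is a binary linear $(4,5/6)$-geometric code. A set of at most $n/96$ bits meets fewer than $N/6$ blocks, and so is uniform. Apply Theorem~\ref{thm:geometric}(i).

(c) We may assume $\varepsilon<1$. Use Lemma~\ref{lem:codes} with $R=1-\varepsilon/2$, $\ell-1\ge4/\varepsilon$ and $n=N$, and apply Theorem~\ref{thm:geometric}(i) with $k=1$.
\end{proof}

\paragraph{Statistical queries}
We end with the statistical query bound mentioned in the introduction. For a key $\kappa$, let $\mu_\kappa$ be the law of one row of $\cP_{C,\eta,T}$ given $\kappa$. Let $U$ be uniform on $\Sigma^n$.

\begin{lemma}\label{lem:sq}
Let $C$ be a linear code of dual distance $d$. For every $\phi:\Sigma^n\to[-1,1]$,
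\[
\E_\kappa\Big[\big(\E_{\mu_\kappa}\phi-\E_U\phi\big)^2\Big]\le(1-\eta)^{2d}.
\]
\end{lemma}

\begin{proof}
Write $\tau_x(v)=\tau'_x(v+u_{\pi(x)})$, where the $\tau'_x$ are uniform permutations and $u\in\Sigma^n$ is an independent uniform vector. This does not change the law of the key. Condition on $\pi$ and the $\tau'_x$, and let $\psi(v)=\phi\big((\tau'_x(v_{\pi(x)}))_{x\in[n]}\big)$. Expand $\psi$ in the additive characters $\chi_w$ of $\Sigma^n$. The noise commutes with the permutations and multiplies $\chi_w$ by $(1-\eta)^{\mathrm{wt}(w)}$, where $\mathrm{wt}$ is the Hamming weight. Hence
\[
\E_{\mu_\kappa}\phi-\E_U\phi=\sum_{w\in C^\perp\setminus\{0\}}\widehat\psi(w)\,(1-\eta)^{\mathrm{wt}(w)}\chi_w(u).
\]
Every $w$ in this sum has weight at least $d$. Parseval's identity in $u$ gives the claim.
\end{proof}

Answer each query of a statistical query algorithm by its mean under $U$. By Chebyshev's inequality, $J$ such answers are all within tolerance $(1-\eta)^{d/2}$ of the means under $\mu_\kappa$, except with probability $J(1-\eta)^d$ over the key. For $d=\Omega(n)$ and constant $\eta>0$, distinguishing at this tolerance therefore takes $2^{\Omega(n)}$ queries.

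\section{Low-Degree Conjecture vs Adversarial Corruptions}\label{sec:graphs}

This section proves Theorem~\ref{thm:graph-informal}, in the following form.

\begin{theorem}\label{thm:graph}
There is a constant $\varepsilon>0$ and, for all large $n$, an $S_n$-invariant distribution $\cP_n$ on $n$-vertex graphs, samplable in polynomial time, with the following properties.
\begin{itemize}
\item \textbf{Uniform on linear-size sets:} any set of at most $n/96$ vertices induces a uniformly random graph. In particular, the advantage against $G(n,1/2)$ is zero at degree $\lfloor n/192\rfloor$.
\item \textbf{Distinguishable after corruption:} a randomized polynomial-time algorithm accepts $G(n,1/2)$ with probability at most $n^{-2}$. It accepts with probability $1-\exp(-\Omega(n^{2/3}))$ every graph that differs in at most $\varepsilon\binom n2$ pairs from a graph in the support of $\cP_n$.
\end{itemize}
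\end{theorem}

Resampling each pair with probability $\varepsilon$ changes at most $\varepsilon\binom n2$ pairs with high probability. So the theorem covers the noise in Hopkins' conjecture.

We use the embedding of \cite{Mao26}, with the binary code $C_n$ of Theorem~\ref{thm:main}(b) in place of a Reed--Muller code.

\begin{definition}[Planted distribution $\cP_n$]
Let $v_1,\dots,v_n\in\F_2^K$ be the columns of a generator matrix of $C_n$.
\begin{enumerate}[(1)]
\item Draw a uniform alternating bilinear form $\omega$ on $\F_2^K$ and a uniform $\pi\in S_n$.
\item Output the graph with adjacency matrix $X_{x,x'}=\omega(v_{\pi(x)},v_{\pi(x')})$.
\end{enumerate}
\end{definition}

The matrix $X$ is symmetric with zero diagonal. The distribution is clearly $S_n$-invariant and efficiently samplable. Since $\omega$ is linear in its second argument, every row of $X$ is a codeword of $C_n$ with its coordinates permuted by $\pi$.

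\subsection{Low-Degree Indistinguishability}

\begin{lemma}\label{lem:induced}
Under $\cP_n$, any set of at most $n/96$ vertices induces a uniformly random graph.
\end{lemma}

\begin{proof}
Condition on $\pi$. The dual distance of $C_n$ exceeds $n/96$, so the vectors attached to the chosen vertices are linearly independent. Extend them to a basis of $\F_2^K$. The values of a uniform alternating form on the unordered pairs of distinct basis vectors are independent uniform bits.
\end{proof}

\subsection{Finishing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The first property is Lemma~\ref{lem:induced}, since $D$ edges touch at most $2D$ vertices.

For the second, take $\cA$ and the parameters $\gamma,p,T,a$ from Case (i) of Section~\ref{sec:parameters}, with $k=4$ and $R=5/6$. Recall that $C_n$ has $N>n/16$ blocks. Set $\varepsilon=\gamma(1-p)/32$. The algorithm makes $n$ independent trials and accepts if any of them succeeds. A trial is as follows.
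\begin{enumerate}
\item Draw independent uniform vertices $u_1,\dots,u_T$. The trial fails if two of them coincide.
\item Let $Y$ consist of the rows $u_1,\dots,u_T$ of the adjacency matrix. Overwrite the columns $u_1,\dots,u_T$ of $Y$ with fresh uniform bits.
\item The trial succeeds if $\cA(Y)=1$.
\end{enumerate}

\emph{Null case.} If the input is $G(n,1/2)$ and the $u_t$ are distinct, then $Y$ is uniform. Each trial succeeds with probability at most $n^{-3}$, so the algorithm accepts with probability at most $n^{-2}$.

\emph{Planted case.} Fix a matrix $X$ in the support of $\cP_n$, together with its permutation $\pi$, and an input that differs from $X$ in at most $\varepsilon n^2$ matrix entries. Call a row clean at block $i$ if it agrees with $X$ in the four columns $\pi^{-1}(I_i)$. Let $\delta_i$ be the fraction of all $n$ rows that are not clean at block $i$. Then
\[
\sum_{i=1}^N\delta_i\le\varepsilon n\le16\varepsilon N=\tfrac12\gamma(1-p)N .
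\]
So the set $J$ of blocks with $\delta_i\le1-p$ has size at least $(1-\gamma/2)N$.

At a block in $J$, the $T$ sampled rows are clean independently, each with probability at least $p$. So \eqref{eq:block} applies to it. Fix $h\in J$. In a trial, block $h$ is perfect with probability at least $n^{-1/3}/2$. Now consider three failure events:
\begin{itemize}
\item two sampled vertices coincide, which has probability at most $T^2/n$;
\item a column of block $h$ is overwritten, which has probability at most $4T/n$;
\item more than $\gamma N/4$ blocks of $J$ are bad, which has probability at most $4/(\gamma n)$ by Markov's inequality.
\end{itemize}
With probability at least $n^{-1/3}/4$, block $h$ is perfect and none of these events occurs. The overwritten columns affect at most $T$ blocks. So the number of blocks other than $h$ in which $Y$ agrees with $X$ in at least $a$ rows is at least
\[
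(1-\gamma/2)N-\gamma N/4-T-1\ge(1-\gamma)N .
\]
The rows $u_1,\dots,u_T$ of $X$ are permuted codewords of $C_n$, so \eqref{eq:enough} and Lemma~\ref{lem:planted} show that the trial succeeds. All $n$ trials fail with probability at most $\exp(-n^{2/3}/4)$.
\end{proof}

\end{document}
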